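\documentclass[12pt,twoside,reqno]{amsart}

\usepackage{amsmath, amssymb, amsthm, enumitem}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\Sing}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\td}[1]{\widetilde{#1}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}

\newtheorem*{Claim1}{Claim 1}
\newtheorem*{Claim2}{Claim 2}
\newtheorem*{Claim3}{Claim 3}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}

\title[Dimension five and codimension five]{Bounded Ricci curvature in dimension five and in codimension five}
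\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cheeger and Naber proved that closed $4$-manifolds with bounded Ricci curvature, bounded diameter and volume bounded from below fall into finitely many diffeomorphism types.
In this paper we show that their theorem fails in dimension $5$.
We construct infinitely many pairwise non-homeomorphic $5$-manifolds, all homotopy equivalent to the lens space $S^5/\IZ_3$, each of which carries metrics of volume at least $3$ with $|{\Ric} - 4g|$ arbitrarily small.

We also show that the limit spaces of this theory need not be topologically tame.
For $n \geq 6$, every non-empty compact subset of $S^{n-5}$ is bi-Lipschitz equivalent to the singular set of a noncollapsed limit of closed $n$-manifolds with bounded Ricci curvature.
Such limits realize uncountably many homeomorphism types and need not be triangulable.
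\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the main results}
\subsection{Introduction}
Denote by $\MM(n,v,D)$ the class of closed Riemannian $n$-manifolds $(M,g)$ with
\[ -n g \leq \Ric \leq n g, \qquad \vol (M,g) \geq v > 0, \qquad \diam (M,g) \leq D. \]
A Gromov-Hausdorff limit $X$ of such manifolds is a manifold away from a closed singular set $\Sing$ (see \cite{And90, CC97}).
Cheeger and Naber \cite{CN15} proved that $\Sing$ has codimension at least $4$.
Moreover, $\Sing$ has finite $(n-4)$-dimensional measure \cite{JN21} and its strata are rectifiable \cite{CJN21}.
Bamler \cite{Bam17} extended the codimension $4$ theory to singular Einstein spaces, such as those that arise from Ricci flows with bounded scalar curvature.

One of the main purposes of this regularity theory is to control topology.
In dimension $4$ it does so completely: the limits are orbifolds, and $\MM(4,v,D)$ contains only finitely many diffeomorphism types \cite{CN15}.
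Cheeger and Naber point out that finiteness cannot be expected from dimension $6$ on, referring to Calabi-Yau examples of Hein and Naber with unbounded third Betti number.
This leaves two basic questions (compare the problems collected in \cite{CN15, Nab14}).
\begin{enumerate}[label=(Q\arabic*)]
\item Does $\MM(5,v,D)$ contain only finitely many diffeomorphism types?
\item Are the limit spaces tame in every dimension? For example, are they homeomorphic to real analytic varieties?
\end{enumerate}

There was some evidence for positive answers.
Finiteness holds in every dimension under an additional $L^{n/2}$-bound on the curvature \cite{AC91}.
In dimension $5$, the singular set of a limit is contained in countably many Lipschitz curves and points \cite{HO25}.
Limits of polarized K\"ahler manifolds in $\MM(n,v,D)$ are projective varieties \cite{DS14}.
The familiar examples with unbounded topology in low dimensions, or with fractal singular sets, give up one of the hypotheses.
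Perelman's manifolds \cite{Per97} and the Cantor singular sets of Li and Naber \cite{LN20} (see also \cite{Nab20}) have no upper Ricci bound.
The recently found infinite families of positive Einstein $4$-manifolds \cite{BL26, CS26, Ozu26} have no lower volume bound.

In this paper we answer both questions in the negative.
As far as we know, both were open.
In our examples the Ricci curvature can be pinched as closely as we like.
The metrics are not exactly Einstein, however, and we do not decide (Q1) or (Q2) within the class of Einstein metrics.

\subsection{Failure of finiteness in dimension five}
Let $\zeta = e^{2\pi i/9}$ and let $\Gamma \subset U(2)$ be the cyclic group of order $9$ generated by
\[ \gamma := \diag (\zeta, \zeta^2). \]
It acts freely on $S^3$.
We also let it act on the round sphere $S^5 \subset \IC \times \IC^2$, trivially on the first factor.
The orbifold $S^5/\Gamma$ has volume $\pi^3/9 > 3$ and is singular along one circle.

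\begin{Theorem} \label{Thm:five}
There are closed smooth $5$-manifolds $M_0, M_1, M_2, \ldots$ with the following properties:
\begin{enumerate}[label=(\alph*)]
\item Each $M_j$ is covered by $S^5$ and is homotopy equivalent to the lens space $S^5/\IZ_3$.
\item Each homeomorphism type occurs only finitely often among the $M_j$.
\item For every $j$ and every $\eta > 0$ there is a smooth metric $g$ on $M_j$ with
\[ |{\Ric} - 4 g| < \eta, \qquad \big| \vol (M_j, g) - \tfrac19 \pi^3 \big| < \eta, \qquad d_{GH} \big( (M_j, g), S^5/\Gamma \big) < \eta. \]
\end{enumerate}
\end{Theorem}

Myers' theorem bounds the diameter, so we obtain:

\begin{Corollary}
The class $\MM(5,3,4)$ contains infinitely many homeomorphism types within a single homotopy type.
\end{Corollary}

By \cite{CN15}, five is the lowest dimension in which finiteness can fail.

\subsection{Prescribed singular sets in codimension five}
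Let $Y$ be the product of two round $2$-spheres of radius $1/\sqrt{3}$.
Its metric $g_Y$ satisfies $\Ric = 3 g_Y$, so the $5$-dimensional cone $C(Y)$ is Ricci flat.

\begin{Theorem} \label{Thm:singular}
For every $n \geq 6$ there is a $v = v(n) > 0$ with the following property.
Let $K \subset S^{n-5}$ be compact and non-empty and let $\eta > 0$.
Then there are smooth metrics $g_i$ on $S^{n-2} \times S^2$ with
\[ |{\Ric_{g_i}} - (n-1) g_i| < \eta, \qquad \vol (S^{n-2} \times S^2, g_i) \geq v, \]
that converge in the Gromov-Hausdorff sense to a space $X$ such that:
\begin{enumerate}[label=(\alph*)]
\item The singular set $\Sing \subset X$ is bi-Lipschitz equivalent to $K$. Away from $\Sing$, the limit and the convergence are smooth.
\item At every point of $\Sing$ the tangent cone is unique and equal to $\IR^{n-5} \times C(Y)$.
\item No point of $\Sing$ has a neighborhood that is homeomorphic to $\IR^n$.
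\end{enumerate}
\end{Theorem}

\begin{Corollary} \label{Cor:wild}
For every $n \geq 6$ there are $v, D$ such that the limits of manifolds in $\MM(n,v,D)$ realize uncountably many homeomorphism types.
Their singular sets can have any Hausdorff dimension in $[0,n-5]$ and can be Cantor sets of positive $(n-5)$-dimensional measure.
Some of these limits are not homeomorphic to any simplicial complex, and hence not to any real analytic variety.
\end{Corollary}

Theorem \ref{Thm:singular} is an intrinsic counterpart of Simon's construction of stable minimal hypersurfaces with prescribed singular set in a perturbed ambient metric \cite{Sim23}.

\subsection{Outline of the proofs}
To prove Theorem \ref{Thm:five}, we replace the cone $\IC^2/\Gamma$ along the singular circle by a small Ricci flat ALE space $N$, and we let $N$ rotate about $j$ times as we travel around the circle.
The rotation is an isometry of the cone but not of $N$, and the $\rho$-invariant of Atiyah, Patodi and Singer counts the turns.
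The resulting manifolds are fake lens spaces, of the kind studied in \cite{Orl69, BPW71}.
The space $N$ is one of the quotients of Gibbons-Hawking spaces \cite{GH78} described by \c{S}uvaina \cite{Suv12} and Wright \cite{Wri12}.

A direct gluing produces Ricci curvature of order $j^2$, however small $N$ is.
We cancel this error explicitly by a Kaluza-Klein ansatz, which is available because the K\"ahler form of $N$ is exact.
The ansatz contains the infinitesimal K\"ahler-Einstein deformation of $N$, a correction familiar from K\"ahler-Einstein smoothings (compare \cite{Spo14}).
The price is a Weyl curvature of order $j^2$ along the singular circle, which the round metric does not have.
For Einstein metrics, a mismatch of this kind is the obstruction found by Biquard \cite{Biq13} (see also \cite{Ozu22}).
But a pointwise pinching of the Ricci curvature leaves the Weyl curvature along a circle free, and so the two metrics can still be joined.

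To prove Theorem \ref{Thm:singular}, we start from the spherical join of $S^{n-5}$ and $Y$.
We replace the cone $C(Y)$ by B\"ohm's Ricci flat metric on $\IR^3 \times S^2$ (see \cite{Boh98, Boh99}), at a scale that varies along $S^{n-5}$ and, in the limit, vanishes exactly on $K$.
The error caused by the varying scale is unbounded near $K$, and we again cancel it explicitly.
This time a symmetry argument shows that there is no mismatch of curvature at all.

Sections \ref{sec:flex}--\ref{sec:topology} contain the proof of Theorem \ref{Thm:five}, and sections \ref{sec:Bohm}--\ref{sec:limit} that of Theorem \ref{Thm:singular}.
The two parts are independent.

\subsection{Conventions}
A point of a limit space is \emph{singular} if one of its tangent cones is not Euclidean.
We write $\triangle = \tr \nabla^2$ and $d^c = i (\bar\partial - \partial)$, so that the K\"ahler form of $\IC^2$ is $\frac12 dd^c (\frac12 |z|^2)$.
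The linearization of the Ricci tensor at a metric $G$ is
\[ \Ric'_G (P)_{ab} = \tfrac12 \big( \nabla^c \nabla_a P_{cb} + \nabla^c \nabla_b P_{ca} - \triangle P_{ab} - \nabla_a \nabla_b \tr P \big). \]
If $|P| \leq \frac12$, then comparing the two Levi-Civita connections gives
\begin{equation} \label{eq:Taylor}
 \Ric_{G+P} = \Ric_G + \Ric'_G (P) + O \big( |P| |\nabla^2 P| + |\nabla P|^2 \big),
\end{equation}
with a constant that only depends on the dimension.

\section{Changing the curvature along a circle} \label{sec:flex}
In this section we join two metrics that are Einstein along a circle and agree there to first order.
The lemma is an instance of Gromov's local flexibility principle (see \cite{Gro86, BH22}), and arguments of this type for the Ricci curvature appear in \cite{GY86}.
We include the short proof.

\begin{Lemma} \label{Lem:flex}
Let $g_0, g_1$ be smooth metrics near $S^1 \times \{ 0 \} \subset S^1 \times \IC^2$, with coordinates $(x,z)$.
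Assume that $g_1 - g_0 = O(|z|^2)$ and that both metrics satisfy $\Ric = 4g$ at all points of $S^1 \times \{ 0 \}$.
Then for all $\eta, \delta > 0$ there is a smooth function $\chi = \chi (|z|) \in [0,1]$, equal to $1$ near $z = 0$ and supported in $\{ |z| < \delta \}$, such that $g = (1-\chi) g_0 + \chi g_1$ satisfies $|{\Ric_g} - 4g| < \eta$ on the support of $\chi$.
\end{Lemma}

\begin{proof}
Fix a smooth $\xi : \IR \to [0,1]$ with $\xi = 1$ on $(-\infty, -2]$ and $\xi = 0$ on $[-1, \infty)$.
For $T \geq 1$ set $\chi = \xi (T^{-1} \log |z|)$.
This function is supported in $\{ |z| \leq e^{-T} \}$, and
\[ |z| \, |\partial \chi| + |z|^2 \, |\partial^2 \chi| \leq C T^{-1}. \]
Since $g_1 - g_0 = O(|z|^2)$ and $\partial (g_1 - g_0) = O(|z|)$, every term in the $2$-jet of $g$ that contains a derivative of $\chi$ is $O(T^{-1})$.
Let $(x,z)$ be a point in the support of $\chi$ and set $c = \chi(|z|)$.
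It follows that the $2$-jet of $g$ at $(x,z)$ differs by $O(T^{-1})$ from the $2$-jet of $(1-c) g_0 + c g_1$ at $(x,0)$.

The metrics $g_0$ and $g_1$ have the same $1$-jet at $(x,0)$, and for a fixed $1$-jet the Ricci tensor is an affine function of the second derivatives.
So $(1-c) g_0 + c g_1$ satisfies $\Ric = 4g$ at $(x,0)$.
Hence $|{\Ric_g} - 4g| \leq C T^{-1}$ at $(x,z)$, and we choose $T$ large.
\end{proof}

\section{An ALE space with exact K\"ahler form}
In this section we describe the space $N$ and solve two Poisson equations on it.
Let $\Gamma_0 \subset \Gamma$ be the subgroup generated by $\gamma^3 = \diag (\zeta^3, \zeta^{-3})$.

\begin{Proposition} \label{Prop:ALE}
There are a complete Ricci flat K\"ahler surface $(N, g_N, I, \omega)$, smooth functions $u > 0$ and $\varphi$ on $N$, a holomorphic isometry $\tau$ that preserves $u$ and $\varphi$, and an identification of the complement of a compact subset of $N$ with $\{ |z| > R \} / \Gamma \subset \IC^2/\Gamma$, such that:
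\begin{enumerate}[label=(\alph*)]
\item $dd^c u = 2 \omega$, $\triangle u = 4$ and $\triangle \varphi = u$.
\item On the end, $\tau (z) = \zeta^3 z$.
\item As $\eps \to 0$, the pullbacks of $\eps^2 g_N$, $I$, $\eps^2 u$, $\eps^4 \varphi$ by $z \mapsto z/\eps$ converge in $C^\infty_{\mathrm{loc}} (\IC^2 \setminus \{ 0 \})$ to the Euclidean metric, the standard complex structure, $\frac12 |z|^2$ and $\frac1{48} |z|^4$.
\item $|\nabla^l u| \leq C_l u^{1 - l/2}$ and $|\nabla^l \varphi| \leq C_l u^{2-l/2}$ for all $l \geq 0$.
\item The universal cover $\td{N}$ has degree $3$, and its end is $\{ |z| > R \} / \Gamma_0$.
The map $z \mapsto \zeta^3 z$ on this end extends to a lift $\td\tau$ of $\tau$ that commutes with the deck transformations.
We have $H_2 (\td{N}; \IZ) \cong \IZ^2$ and $\det (1 - \td\tau_*) = 3$.
\end{enumerate}
\end{Proposition}

\begin{proof}
We recall the Gibbons-Hawking construction \cite{GH78}.
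Write the points of $\IR^3 = \IC \times \IR$ as $X = (X_1 + i X_2, X_3)$, and for $l = 0,1,2$ set
\[ P_l = (e^{2\pi i l/3}, 0), \qquad r_l = |X - P_l|, \qquad V = \tfrac12 \big( r_0^{-1} + r_1^{-1} + r_2^{-1} \big). \]
Over $\IR^3 \setminus \{ P_0, P_1, P_2 \}$ there is a circle bundle with a connection form $\theta$ such that $d\theta = * dV$.
Adding one point over each $P_l$ gives a complete, simply connected, Ricci flat K\"ahler surface $\td{N}$ with
\[ g = V |dX|^2 + V^{-1} \theta^2, \qquad \omega = V dX_1 \wedge dX_2 + dX_3 \wedge \theta. \]
Its $(1,0)$-forms are spanned by $dX_1 + i dX_2$ and $V dX_3 + i \theta$.
Near the point over $P_l$, the map $X - P_l$ is the quadratic Hopf map in suitable smooth coordinates.
So $X$ and the $r_l$ are smooth on $\td{N}$.
The group $H_2 (\td{N}; \IZ) \cong \IZ^2$ is generated by the three spheres over the oriented edges of the triangle $P_0 P_1 P_2$, whose sum is zero.

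Define
\[ u = r_0 + r_1 + r_2, \qquad \varphi = \tfrac14 |X|^2 + \tfrac16 \sum_{l < l'} \Big( r_l r_{l'} + 3 \log \big( r_l + r_{l'} + \sqrt{3} \big) \Big). \]
On functions of $X$ we have $\triangle = V^{-1} \triangle_{\IR^3}$.
Since $|P_l - P_{l'}| = \sqrt{3}$, we find
\begin{gather*}
 \triangle_{\IR^3} r_l = \frac2{r_l}, \qquad \triangle_{\IR^3} (r_l r_{l'}) = 3 \Big( \frac{r_l}{r_{l'}} + \frac{r_{l'}}{r_l} \Big) - \frac3{r_l r_{l'}}, \\
 \triangle_{\IR^3} \log \big( r_l + r_{l'} + \sqrt3 \big) = \frac1{r_l r_{l'}}.
\end{gather*}
(The last identity is due to Fock.)
Hence $\triangle_{\IR^3} u = 4V$ and $\triangle_{\IR^3} \varphi = V u$.
All $P_l$ lie in the plane $X_3 = 0$, so $\partial_3 u = 2 X_3 V$ and
\[ d^c u = \partial_1 u \, dX_2 - \partial_2 u \, dX_1 + 2 X_3 \theta. \]
In $dd^c u$ the coefficients of $dX_2 \wedge dX_3$ and $dX_3 \wedge dX_1$ cancel.
The coefficient of $dX_1 \wedge dX_2$ is $4V - \partial_3^2 u + 2 X_3 \partial_3 V = 2V$.
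So $dd^c u = 2\omega$, and (a) holds on $\td{N}$.

The flat cone $\IC^2/\Gamma_0$, with its standard K\"ahler form, arises from the same ansatz with
\[ X = \big( \tfrac13 z_1 z_2, \tfrac16 (|z_1|^2 - |z_2|^2) \big), \qquad |z|^2 = 6 |X|, \qquad V_0 = \tfrac32 |X|^{-1} \]
and a connection form $\theta_0$.
On $\{ |X| > 2 \}$, the closed form $*d(V - V_0)$ is $O(|X|^{-4})$ and invariant under the rotation by $2\pi/3$ about the $X_3$-axis.
Radial integration from infinity gives an invariant primitive $a = O(|X|^{-3})$, with corresponding bounds on all derivatives.
The connections $\theta$ and $\theta_0 + a$ have the same curvature and $\{ |X| > 2 \}$ is simply connected.
So we can identify the two bundles over this set in such a way that $\theta = \theta_0 + a$.
This is our chart for the end.
Assertion (c) now follows from the formulas, since $3 |X| = \frac12 |z|^2$ and $\frac34 |X|^2 = \frac1{48} |z|^4$.
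Assertion (d) follows from (c) and the positivity of $u$.

On the end, $\gamma$ and $\zeta^3 \id$ are commuting bundle automorphisms that preserve $\theta$.
They cover the rotations by $2\pi/3$ and $4\pi/3$.
These rotations preserve $V$, so they lift to connection preserving automorphisms over all of $\IR^3 \setminus \{ P_0, P_1, P_2 \}$.
Over a connected base such lifts are unique up to the circle action.
Therefore $\gamma$ and $\zeta^3 \id$ extend to commuting holomorphic isometries $\td\gamma$ and $\td\tau$ of $\td{N}$ that preserve $u$ and $\varphi$.
Since $\td\tau$ permutes the three spheres cyclically, $\det (1 - \td\tau_*) = 3$.

Finally, $\td\gamma$ has order $3$, and its fixed points can only lie over the $X_3$-axis.
This axis misses the $P_l$, and $\td\gamma$ preserves the connection.
So $\td\gamma$ rotates all fibers over the axis by the same angle.
This angle is not zero, because $\Gamma$ acts freely on $S^3$.
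Thus $\td\gamma$ has no fixed point, and all the data descend to $N := \td{N} / \langle \td\gamma \rangle$.
\end{proof}

\section{Almost Einstein metrics on twisted $5$-manifolds}
In this section we define the manifolds $M_j$ and construct their metrics.

Let $L = S^3/\Gamma$, and let $N' \subset N$ be the compact domain bounded by a large coordinate sphere, so that $\partial N' = L$.
Consider the mapping torus
\[ A := (\IR \times N') \big/ (x + 2\pi, q) \sim (x, \tau (q)). \]
For $j \geq 0$ set $k := j + \frac13$ and
\[ \Psi_j (x,z) := (x, e^{ikx} z). \]
Since $e^{2\pi i k} = \zeta^3$, this formula defines a diffeomorphism $\partial A \to S^1 \times L$, where $S^1 = \IR / 2\pi \IZ$.
We define
\begin{equation} \label{eq:Mj}
 M_j := A \cup_{\Psi_j} (D^2 \times L).
\end{equation}
For the rest of this section $j$ is fixed, and constants may depend on $j$.

For $\eps > 0$ write $g_\eps = \eps^2 g_N$, $\omega_\eps = \eps^2 \omega$, $u_\eps = \eps^2 u$, $\varphi_\eps = \eps^4 \varphi$ and $\ell = u_\eps^{1/2}$.
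Proposition \ref{Prop:ALE}(a) holds for the rescaled data, and with respect to $g_\eps$
\begin{equation} \label{eq:weights}
 |\nabla^l u_\eps| \leq C_l \ell^{2-l}, \qquad |\nabla^l \varphi_\eps| \leq C_l \ell^{4-l},
\end{equation}
uniformly in $\eps$.
So there is a $\delta_0 > 0$, independent of $\eps$, such that
\[ \hat\omega := \omega_\eps - 6 \, dd^c \varphi_\eps \]
is the K\"ahler form of a metric $\hat{g}$ on $\{ \ell < \delta_0 \}$ with $\frac12 g_\eps \leq \hat{g} \leq 2 g_\eps$.
On $\IR \times \{ \ell < \delta_0 \}$ we define
\begin{equation} \label{eq:KK}
 G_\eps := e^{2\sigma} \big( dx + k \, d^c u_\eps \big)^2 + e^{-\sigma} \hat{g}, \qquad \sigma := (k^2 - 1) u_\eps.
\end{equation}
This metric is invariant under $\tau$ and under translations in $x$.

\begin{Lemma} \label{Lem:KK}
We have $|{\Ric_{G_\eps}} - 4 G_\eps| \leq C \ell$, where $C$ is independent of $\eps$.
\end{Lemma}

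\begin{proof}
Unless indicated otherwise, norms and derivatives refer to $g_\eps$.
We have
\[ \log \big( \hat\omega^2 / \omega_\eps^2 \big) = - 6 \triangle \varphi_\eps + Q = - 6 u_\eps + Q, \]
where $Q$ is a fixed smooth function of the tensor $dd^c \varphi_\eps$ that vanishes to second order at zero.
By (\ref{eq:weights}),
\[ |\nabla^2 Q| \leq C \big( |\nabla^2 \varphi_\eps| |\nabla^4 \varphi_\eps| + |\nabla^3 \varphi_\eps|^2 \big) \leq C \ell^2. \]
As $g_\eps$ is Ricci flat, the Ricci form of $\hat{g}$ is $-\frac12 dd^c (-6u_\eps + Q) = 6 \omega_\eps + O(\ell^2)$.

Let $g' = e^{-\sigma} \hat{g}$.
Then $g' - g_\eps = O(\ell^2)$, $\nabla g' = O(\ell)$ and $d\sigma = O(\ell)$.
The formula for a conformal change in dimension $4$ gives
\[ \Ric_{g'} = 6 g_\eps + \nabla^2 \sigma + \tfrac12 (\triangle \sigma) g_\eps + O(\ell^2), \qquad \triangle \sigma = 4(k^2-1). \]
Set $f = e^\sigma$ and $F = k \, dd^c u_\eps = 2k \omega_\eps$.
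Let $e_0 = f^{-1} \partial_x$ and let $e_1, \ldots, e_4$ be the horizontal lift of a $g'$-orthonormal frame.
The Kaluza-Klein formulas for (\ref{eq:KK}) read, with all operations on the right taken in $g'$,
\begin{align*}
 \Ric_{00} &= - f^{-1} \triangle f + \tfrac14 f^2 F_{ab} F^{ab}, \\
 \Ric_{0a} &= \tfrac12 f^{-2} \nabla^b (f^3 F_{ab}), \\
 \Ric_{ab} &= (\Ric_{g'})_{ab} - f^{-1} \nabla_a \nabla_b f - \tfrac12 f^2 F_{ac} F_b{}^c.
\end{align*}
With respect to $g_\eps$, the form $F$ is parallel and $F_{ac} F_b{}^c = 4k^2 (g_\eps)_{ab}$.
Hence $\Ric_{0a} = O(\ell)$.
In $\Ric_{ab}$ the two Hessians of $\sigma$ cancel, and we obtain
\begin{align*}
 \Ric_{00} &= - 4(k^2-1) + 4k^2 + O(\ell^2) = 4 + O(\ell^2), \\
 \Ric_{ab} &= \big( 6 + 2(k^2-1) - 2k^2 \big) \delta_{ab} + O(\ell^2) = 4 \delta_{ab} + O(\ell^2). \qedhere
\end{align*}
\end{proof}

\begin{Proposition} \label{Prop:metrics}
The manifolds (\ref{eq:Mj}) satisfy assertion (c) of Theorem \ref{Thm:five}.
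\end{Proposition}

\begin{proof}
We use the rescaled chart of Proposition \ref{Prop:ALE}(c) on the end of $N$, and count the rest of $N$ as part of every set $\{ |z| \leq t \}$.
As $\eps \to 0$, the metrics $G_\eps$ converge smoothly away from $z = 0$ to the metric $G_0$ that (\ref{eq:KK}) produces from the flat metric and the polynomials $\frac12 |z|^2$ and $\frac1{48} |z|^4$.
This metric is smooth near $\IR \times \{ 0 \} \subset \IR \times \IC^2$, and it is invariant under $U(2)$ and under translations in $x$.
By Lemma \ref{Lem:KK} and continuity, it satisfies $\Ric = 4 G_0$ along $\IR \times \{ 0 \}$.
With $\alpha = d^c (\frac12 |z|^2)$, we have
\[ G_0 = dx^2 + 2k \, dx \, \alpha + |dz|^2 + O(|z|^2). \]

Parametrize $S^5$ near the fixed circle of $\Gamma$ by $(x,z) \mapsto (\sqrt{1 - |z|^2} \, e^{ix}, z)$.
The round metric is $g_S = dx^2 + |dz|^2 + O(|z|^2)$.
Therefore
\[ \Psi_j^* g_S = dx^2 + |dz + i k z \, dx|^2 + O(|z|^2) = G_0 + O(|z|^2). \]
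The metric $(\Psi_j)_* G_0$ is $2\pi$-periodic in $x$, so Lemma \ref{Lem:flex} applies to $g_S$ and $(\Psi_j)_* G_0$.
For any small $\delta > 0$, it gives a $\Gamma$-invariant metric $g^*$ on $S^5$ with $|{\Ric} - 4 g^*| < \eta/2$, which is round outside $\{ |z| < \delta \}$ and equal to $(\Psi_j)_* G_0$ on $\{ |z| \leq 3\delta' \}$ for some $\delta' > 0$.
We decrease $\delta'$ until Lemma \ref{Lem:KK} gives $|{\Ric_{G_\eps}} - 4 G_\eps| < \eta$ on $\{ |z| \leq 3 \delta' \}$ for all small $\eps$.

Now fix a cutoff function of $|z|$ and use it to interpolate between $G_\eps$ on $\{ |z| \leq \delta' \}$ and $G_0$ on $\{ 2\delta' \leq |z| \leq 3\delta' \}$.
The result descends to $A$.
Via $\Psi_j$, it matches $g^*$ on the part $\{ |z| \geq 3\delta' \} \cong D^2 \times L$ of $S^5/\Gamma$.
We obtain a smooth metric $g$ on $M_j$.
Since $G_\eps \to G_0$ smoothly on $\{ \delta' \leq |z| \leq 2\delta' \}$, we have $|{\Ric} - 4g| < \eta$ on $M_j$ for small $\eps$.

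It remains to compare $(M_j, g)$ with $S^5/\Gamma$.
They agree outside the tubes $\{ |z| \leq \delta \}$.
For small $\eps$, the tube in $M_j$ is $(1 + O(\delta))$-bi-Lipschitz to a locally product bundle over $S^1$ whose fibers have diameter $O(\delta)$ and volume $O(\delta^4)$.
So the volumes differ by $O(\delta^4)$.
Collapsing the tube to $S^1$ and stretching the distance from it linearly defines a $(1 + O(\delta))$-Lipschitz surjection $M_j \to S^5/\Gamma$, which moves points outside the tube by $O(\delta)$.
Conversely, two points outside the tube can be joined outside the tube by a curve whose length exceeds their distance in $S^5/\Gamma$ by $O(\delta)$.
So the Gromov-Hausdorff distance is $O(\delta)$, and we choose $\delta$ small.
\end{proof}

\section{The $\rho$-invariant and proof of Theorem \ref{Thm:five}} \label{sec:topology}
In this section we show that the manifolds $M_j$ are homotopy equivalent, but fall into infinitely many diffeomorphism types.

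\begin{Lemma} \label{Lem:homotopy}
The manifolds $M_j$ satisfy assertion (a) of Theorem \ref{Thm:five}.
\end{Lemma}

\begin{proof}
Let $\td{L} = S^3/\Gamma_0$ and let $\td{A}$ be the mapping torus of $\td\tau$ on the preimage of $N'$ in $\td{N}$.
Then
\[ \td{M}_j := \td{A} \cup_{\Psi_j} (D^2 \times \td{L}) \]
covers $M_j$ with deck group $\Gamma/\Gamma_0 \cong \IZ_3$.
The group $\pi_1 (\td{A}) \cong \IZ$ is generated by the boundary of a disk $D^2 \times \{ \mathrm{pt} \}$, and $\pi_1 (\td{L})$ dies in $\td{N}$.
So $\td{M}_j$ is simply connected.

By the Wang sequence and Proposition \ref{Prop:ALE}(e), we have $H_2 (\td{A}) \cong \operatorname{coker} (1 - \td\tau_*) \cong \IZ_3$.
Moreover, $H_2 (\td{L}) = 0$ and $H_1 (S^1 \times \td{L}) \to H_1 (\td{A}) \oplus H_1 (D^2 \times \td{L})$ is injective.
By the Mayer-Vietoris sequence, $H_2 (\td{M}_j)$ is a quotient of $\IZ_3$.
The linking form of a closed oriented $5$-manifold is non-degenerate and skew-symmetric, and $\IZ_3$ carries no such form.
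So $H_2 (\td{M}_j) = 0$, and $\td{M}_j$ is a homotopy $5$-sphere.
It is therefore diffeomorphic to $S^5$ (see \cite{Sma62}).

A free quotient of $S^5$ by $\IZ_3$ is homotopy equivalent to a lens space \cite[\S 14E]{Wal99}, and there is only one $5$-dimensional lens space with this group.
\end{proof}

Let $M$ be a closed oriented $5$-manifold and $a$ a flat Hermitian line bundle on $M$.
The number $\rho (M,a) \in \IR$ of Atiyah, Patodi and Singer is an invariant of the oriented diffeomorphism type of the pair.
It is additive under disjoint unions and changes sign with the orientation.
We need two facts about it, which are special cases of \cite[Theorem 2.4 and the rest of \S 2]{APS75} and the $G$-signature theorem \cite[\S\S 6--7]{AS68}.
\begin{enumerate}[label=($\rho$\arabic*)]
\item If $(M,a)$ is the boundary of a compact oriented pair $(W,a)$ and the intersection form on $H_3 (W;a)$ vanishes, then $\rho (M,a) = 0$.
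(The untwisted signature is zero in dimension $6$.)
\item Let a finite group $\Gamma$ act on a compact oriented $6$-manifold $Z$ with $H_3 (Z; \IR) = 0$, preserving the orientation and freely on $\partial Z$.
Then for every character $a : \Gamma \to U(1)$
\[ \rho (\partial Z/\Gamma, a) = \pm \frac1{|\Gamma|} \sum_{h \neq 1} (a(h) - 1) \mathcal{L}(h), \]
where $\mathcal{L}(h)$ is the fixed point term of the $G$-signature theorem.
If the fixed set of $h$ is a $2$-sphere, and its normal bundle is a sum of complex line bundles $E_1, E_2$ on which $h$ acts by $e^{2i\vartheta_1}, e^{2i\vartheta_2}$, then
\[ \mathcal{L}(h) = \big\langle \coth (c_1(E_1) + i \vartheta_1) \coth (c_1(E_2) + i \vartheta_2), [S^2] \big\rangle. \]
\end{enumerate}
Overall signs will play no role.
From now on $a$ denotes the character of $\Gamma$ with $a(\gamma) = e^{2\pi i/3}$.
It is trivial on $\Gamma_0$, so it defines a flat line bundle on each $M_j$.

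\begin{Proposition} \label{Prop:rho}
We have $|\rho (M_j, a) - \rho (M_0, a)| = \frac83 j$.
\end{Proposition}

\begin{proof}
Both $M_0$ and $M_j$ contain $A$, and we orient them compatibly on $A$.
Let
\[ W = \big( M_0 \times [0,1] \big) \cup \big( A \times [1,2] \big) \cup \big( M_j \times [2,3] \big), \]
with smoothed corners.
The threefold covers fit together, so $a$ extends over $W$.
The boundary of $W$ consists of $M_j$, $-M_0$ and a manifold $P$, which is the union of two copies of $D^2 \times L$ along the map $\Psi_j \circ \Psi_0^{-1} (x,z) = (x, e^{ijx} z)$.
So $P = \partial Z / \Gamma$, where $Z$ is the unit disk bundle of $E \oplus E$ for a line bundle $E \to S^2$ of degree $\pm j$.
Here $\Gamma$ acts fiberwise, and the flat bundle on $P$ is the one associated with the character $a$.

Since $a$ is non-trivial and $\Gamma$ acts trivially on $H_* (S^3; \IC)$, we have $H_* (L; a) = 0$.
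Up to homotopy, $W$ arises from $M_j$ by attaching $D^2 \times L$ along $S^1 \times L$.
So $H_* (W, M_j; a) = 0$.
Hence every class in $H_3 (W; a)$ comes from the boundary, and the intersection form vanishes.
By ($\rho$1), it remains to show that $|\rho (P,a)| = \frac83 j$.

We apply ($\rho$2).
For $l = 1, \ldots, 8$, the element $\gamma^l$ fixes exactly the zero section, with $\vartheta_1 = \pi l/9$ and $\vartheta_2 = 2\pi l/9$.
Let $t = t_l = \cot \vartheta_1$ and $t' = \cot \vartheta_2 = (t^2-1)/2t$.
Using $\coth (i\vartheta) = - i \cot \vartheta$ and $\coth' (i\vartheta) = 1 + \cot^2 \vartheta$, we find $\mathcal{L} (\gamma^l) = \mp i j D(t_l)$, where
\[ D(t) = (1+t^2) t' + t (1 + t'^2) = \tfrac14 \big( 3t^3 + 2t - t^{-1} \big). \]
The terms $l = 3,6$ do not contribute, because $a (\gamma^l) = 1$.
Since $t_{9-l} = - t_l$ and $D$ is odd, the other terms combine to
\[ |\rho (P,a)| = \tfrac19 \sqrt{3} \, j \, \big| D(t_1) + D(t_4) + D(t_7) \big|. \]
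For $l = 1,4,7$ we have $\cot 3\vartheta_1 = 1/\sqrt3$.
So $t_1, t_4, t_7$ are the roots of
\[ t^3 - \sqrt3 \, t^2 - 3t + 1/\sqrt3. \]
By Newton's identities, the sums of $t$, $t^3$ and $t^{-1}$ over these roots are $\sqrt3$, $11 \sqrt3$ and $3\sqrt3$.
Hence $D(t_1) + D(t_4) + D(t_7) = 8 \sqrt3$ and $|\rho (P,a)| = \frac83 j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:five}]
Assertions (a) and (c) are Lemma \ref{Lem:homotopy} and Proposition \ref{Prop:metrics}.
The maximum of $|\rho (M_j, \cdot)|$ over the three characters of $\pi_1 (M_j)$ is an invariant of the unoriented diffeomorphism type.
By Proposition \ref{Prop:rho}, it tends to infinity with $j$.
So each diffeomorphism type occurs finitely often.
A closed topological $5$-manifold carries only finitely many smooth structures up to diffeomorphism \cite{KS77}, and (b) follows.
\end{proof}

\section{Two linear equations on B\"ohm's space} \label{sec:Bohm}
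We now turn to Theorem \ref{Thm:singular}.
Let $B = \IR^3 \times S^2$ and let $s$ be the radial coordinate on $\IR^3$.
By \cite{Boh98, Boh99}, there is a complete, real analytic, Ricci flat metric
\[ g_B = ds^2 + f^2(s) g_{S^2} + h^2(s) g_{S^2} \]
on $B$, where $f$ is odd with $f'(0) = 1$ and $h$ is even and positive.
On the cone $C(Y)$ set
\begin{equation} \label{eq:conedata}
 g_C = ds^2 + s^2 g_Y, \qquad u_C = \tfrac12 s^2, \qquad w_C = - \tfrac1{12} s^4 g_Y.
\end{equation}

\begin{Proposition} \label{Prop:Bohm}
There are a smooth function $u_B = u_B(s)$ with $u_B(0) = 0$ and a smooth symmetric $2$-tensor $w_B$ on $B$ such that
\begin{equation} \label{eq:twoequations}
 \triangle u_B = 5, \qquad \Ric'_{g_B} (w_B) = g_B.
\end{equation}
Moreover, there is a $\delta \in (0,1)$ such that for $s \geq 1$ and all $l \geq 0$ we have, with respect to $g_C$,
\begin{equation} \label{eq:Bohmdecay}
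 |\nabla^l (g_B - g_C)| + s^{-2} |\nabla^l (u_B - u_C)| + s^{-2} |\nabla^l (w_B - w_C)| \leq C_l s^{-\delta - l}.
\end{equation}
\end{Proposition}

\begin{proof}
The convergence of $g_B$ to the cone is due to B\"ohm.
We derive it here because we need a rate.
Let $F = \log f$, $H = \log h$ and $\mu = 2(F' + H')$.
The eigenvalues of the Ricci tensor are
\begin{equation} \label{eq:Riccieigen}
 - F'' - \mu F' + f^{-2}, \qquad - H'' - \mu H' + h^{-2}, \qquad - \mu' - 2 F'^2 - 2 H'^2.
\end{equation}
Set $\psi = F - H$ and $q = \sqrt{fh}$, and denote by a dot the derivative with respect to a variable $t$ with $dt = ds/q$.
The vanishing of (\ref{eq:Riccieigen}) gives
\[ 12 q'^2 = \dot\psi^2 + 4 \cosh \psi, \qquad q'' = - \tfrac14 q \psi'^2, \qquad \ddot\psi + 3 q' \dot\psi + 2 \sinh \psi = 0. \]
Since $q' > 0$ near $s = 0$, the first two equations show that $1/\sqrt3 \leq q' \leq C$ and $|\psi| \leq C$ for $s \geq 1$.
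For small $c > 0$, the quantity $\mathcal{E} = \dot\psi^2 + 4 (\cosh \psi - 1) + c \psi \dot\psi$ is then comparable to $\dot\psi^2 + \psi^2$.
The third equation gives $\dot{\mathcal{E}} \leq - c' \mathcal{E}$ for some $c' > 0$.
As $t$ grows at least like a multiple of $\log s$, we obtain that $\psi$, $\dot\psi$ and $q' - 1/\sqrt3$ are $O(s^{-\delta})$ for some $\delta \in (0,1)$.
The equations control all higher derivatives.
This proves (\ref{eq:Bohmdecay}) for $g_B$.

Define $u_B$ by $u_B (0) = 0$ and $u'_B = 5 (fh)^{-2} \int_0^s (fh)^2$.
It is even, solves $\triangle u_B = 5$ and satisfies (\ref{eq:Bohmdecay}).

We look for $w_B$ in the form $2 a_1 f^2 g_{S^2} + 2 a_2 h^2 g_{S^2}$.
Linearizing the first two expressions in (\ref{eq:Riccieigen}) leads to the system
\begin{equation} \label{eq:linODE}
\begin{aligned}
 a_1'' + \mu a_1' + 2F' (a_1' + a_2') + 2 f^{-2} a_1 &= -1, \\
 a_2'' + \mu a_2' + 2H' (a_1' + a_2') + 2 h^{-2} a_2 &= -1.
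\end{aligned}
\end{equation}
It has a regular singular point at $s = 0$ and is invariant under $s \mapsto -s$.
Its indicial matrix at the exponent $l$ is triangular with diagonal entries $(l+1)(l+2)$ and $l(l+1)$, so it is invertible for $l \geq 2$.
Hence there is an even analytic solution with $a_1(0) = a_2(0) = 0$.
By linearity it exists for all $s$, and it defines a smooth tensor $w_B$.

By (\ref{eq:linODE}), we have $\Ric'_{g_B} (w_B) - g_B = e(s) ds^2$ for a function $e$ that is bounded near $0$.
The linearized contracted Bianchi identity gives $e' + 2\mu e = 0$.
So $e \cdot (fh)^4$ is constant, which forces $e = 0$.
This proves (\ref{eq:twoequations}).

Finally, replace the coefficients in (\ref{eq:linODE}) by those of the cone.
The equations for $a_\pm = a_1 \pm a_2$ become
\[ a_+'' + 8 s^{-1} a_+' + 6 s^{-2} a_+ = -2, \qquad a_-'' + 4 s^{-1} a_-' + 6 s^{-2} a_- = 0. \]
They are solved by $a_1 = a_2 = -s^2/24$, and their indicial roots are $-1$, $-6$ and $\frac12 (-3 \pm i \sqrt{15})$.
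So, in the variable $\log s$, the vector $s^{-2} (a_1, a_2, s a_1', s a_2')$ satisfies an affine system whose coefficients converge at the rate $s^{-\delta}$.
The eigenvalues of the limiting matrix have real part at most $-3$.
By variation of constants, this vector converges to the equilibrium of the limiting system at the rate $s^{-\delta}$.
Thus $a_1, a_2 = - s^2/24 + O(s^{2-\delta})$, and (\ref{eq:linODE}) gives the bounds on the derivatives.
\end{proof}

\section{Resolving a cone at a variable scale}
In this section we smooth a singular Einstein space at a scale that is allowed to vary by an arbitrarily large factor.

Let $m = n-5$, let $(\Sigma, g_\Sigma)$ be the unit sphere $S^m$, and let $\JJ$ be the spherical join of $\Sigma$ and $Y$.
Its metric is
\[ g_\JJ = \cos^2 r \, g_\Sigma + dr^2 + \sin^2 r \, g_Y, \qquad 0 \leq r \leq \tfrac\pi2. \]
It is smooth away from $\Sigma = \{ r = 0 \}$.
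If we replace $Y$ by the unit sphere $S^4$, which has the same Einstein constant, then we obtain the round $S^n$.
So $\Ric_{g_\JJ} = (n-1) g_\JJ$.

Let $M = S^{m+3} \times S^2$ and view $S^{m+3}$ as the join of $\Sigma$ and $S^2$.
Collapsing each sphere $\{ x \} \times S^2$, $x \in \Sigma$, to a point gives a map
\[ \Pi : M \to \JJ, \]
which we use to identify $M \setminus (\Sigma \times S^2)$ with $\JJ \setminus \Sigma$.
On $\{ r < \pi/2 \}$ we denote the projection to $\Sigma$ by $x$, and we regard functions on $\Sigma$ as functions of $x$.

Fix constants $A_0, A_1, \ldots$.
A smooth function $\varrho : \Sigma \to (0, A_0]$ is called \emph{admissible} if
\[ |\nabla^l \varrho| \leq A_l \varrho^{1-l} \qquad \text{for all} \quad l \geq 1. \]
In this section, constants depend only on $n$ and the $A_l$.
In particular, they do not depend on $\min \varrho$.
Given an admissible $\varrho$ and a small $\eps > 0$, we set
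\[ \lambda = \eps \varrho, \qquad b = \lambda^{4 + 9/\delta}, \]
where $\delta$ is the constant from Proposition \ref{Prop:Bohm}.
Then
\begin{equation} \label{eq:logb}
 |\nabla^l \log b| \leq C_l \varrho^{-l} \qquad \text{for all} \quad l \geq 1,
\end{equation}
uniformly in $\eps$.
The substitution $r = b(x) s$ identifies $\{ r < \pi/2 \} \subset M$ with an open subset of $\Sigma \times B$.
On this set we have the warped product metric
\[ G := g_\Sigma + b^2 g_B. \]

\begin{Proposition} \label{Prop:variable}
There are $\eps_0 > 0$ and $C < \infty$ such that to each admissible $\varrho$ and each $\eps < \eps_0$ we can assign a smooth metric $g$ on $M$ with the following properties:
\begin{enumerate}[label=(\alph*)]
\item $|{\Ric_g} - (n-1) g| \leq C \eps$.
\item $g = g_\JJ$ on $\{ r \geq 6 \lambda^4 \}$.
\item $|g - G|_G \leq C \lambda$ on $\{ r \leq 6\lambda^4 \}$.
\item For fixed $\eps$, the values of $g$ over a point $x \in \Sigma$ depend only on the restriction of $\varrho$ to the ball of radius $\lambda(x)$ around $x$.
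\end{enumerate}
\end{Proposition}

The Ricci curvature of $G$ is of order $\varrho^{-2}$, so $G$ needs to be corrected.
Define a symmetric $2$-tensor $S$ and functions $c_1, c_2$ on $\Sigma$ by
\begin{gather*}
 S = - 2 \big( g_\Sigma + b^{-1} \nabla^2 b \big), \qquad c_1 = - \tfrac13 \tr S, \\
 c_2 = m + 4 + b^{-1} \triangle b + 4 b^{-2} |\nabla b|^2 + \tfrac52 c_1.
\end{gather*}
By (\ref{eq:logb}), their derivatives of order $l \geq 0$ are $O(\varrho^{-2-l})$.
We set
\begin{equation} \label{eq:GB}
 G_B := G + P, \qquad P := b^2 u_B S + b^4 \big( c_1 u_B g_B + c_2 w_B \big).
\end{equation}

\begin{Lemma} \label{Lem:inner}
Let $\ell = b (1+s)$.
There is a $c > 0$ such that on $\{ \ell \leq c \varrho \}$ the tensor $G_B$ is a metric with
\[ |G_B - G| \leq C \ell^2 \varrho^{-2}, \qquad |{\Ric_{G_B}} - (n-1) G_B| \leq C \ell \varrho^{-3}. \]
\end{Lemma}

\begin{proof}
We compute over a fixed point $x_0 \in \Sigma$.
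Let $b_0 = b(x_0)$ and write $\bar{g} = b_0^2 g_B$, $\bar{u} = b_0^2 u_B$, $\bar{w} = b_0^4 w_B$.
These rescaled data also satisfy (\ref{eq:twoequations}).
By the warped product formulas,
\begin{equation} \label{eq:RicG}
 \Ric_G = (m-1) g_\Sigma - 5 b^{-1} \nabla^2 b - \big( b^{-1} \triangle b + 4 b^{-2} |\nabla b|^2 \big) \bar{g}.
\end{equation}

Let $\bar\nabla$ be the connection of the product metric $g_\Sigma + \bar{g}$.
By (\ref{eq:Bohmdecay}), a $\bar\nabla$-derivative of $P$ of order $l$ along $B$ and of order $l'$ along $\Sigma$ is $O(\ell^{2-l} \varrho^{-2-l'})$.
The connection $\nabla$ of $G$ differs from $\bar\nabla$ by a tensor that is $O(\varrho^{-1})$ and whose $\bar\nabla$-derivative is $O(\varrho^{-2})$.
It follows that
\[ |\nabla^l P| \leq C \ell^{2-l} \varrho^{-2} \qquad \text{for} \quad l = 0,1,2. \]
It also follows that, up to $O(\ell \varrho^{-3})$, the tensor $\nabla^2 P$ equals the part of $\bar\nabla^2 P$ in which both derivatives are taken along $B$.
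So, up to this error, we may compute $\Ric'_G (P)$ on the product and treat $b, S, c_1, c_2$ as constant.
The three terms of $P$ contribute
\[ - \tfrac52 S - \tfrac12 (\tr S) \bar\nabla^2 \bar{u}, \qquad - c_1 \big( \tfrac32 \bar\nabla^2 \bar{u} + \tfrac52 \bar{g} \big), \qquad c_2 \bar{g}. \]
The Hessians cancel by the choice of $c_1$.
By the choice of $S$ and $c_2$, the sum of the remaining terms and (\ref{eq:RicG}) is $(m+4) (g_\Sigma + \bar{g}) = (n-1) G$.
The remainder in (\ref{eq:Taylor}) is $O(\ell^2 \varrho^{-4})$, and the lemma follows.
\end{proof}

Let $G_C$ be the metric obtained from (\ref{eq:GB}) by replacing $g_B, u_B, w_B$ everywhere with the conical data (\ref{eq:conedata}).
Next, we show that $G_C$ agrees with $g_\JJ$ to second order, after a change of coordinates.
We say that a tensor on a subset of $\JJ \setminus \Sigma$ is $O_2 (\beta)$ if, for $l = 0,1,2$, its $l$-th covariant derivative with respect to $g_\JJ$ is bounded by $C \beta r^{-l}$.

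\begin{Lemma} \label{Lem:Fermi}
For small $\eps$ there is a diffeomorphism $\Phi$ of $\JJ \setminus \Sigma$, equal to the identity on $\{ r \geq 6\lambda^4 \}$, such that the Einstein metric $\td{g} := \Phi_* g_\JJ$ satisfies
\[ \td{g} - g_\JJ = O_2 (r/\varrho) \quad \text{on } \{ r \leq 6\lambda^4 \}, \qquad \td{g} - G_C = O_2 (r^3/\varrho^3) \quad \text{on } \{ r \leq 2 \lambda^4 \}. \]
\end{Lemma}

\begin{proof}
Replace $Y$ by $S^4$ throughout.
This turns $g_\JJ$ into the round metric $g_{S^n}$, and $G_C$ into an $O(5)$-invariant metric $G_E$.
It suffices to find an $O(5)$-equivariant map with the stated properties for these two metrics, which only changes the variables $(x,r)$.
Indeed, all tensors involved are sums of a tensor in $(x,r)$ and a function of $(x,r)$ times the fiber metric.
The norms of their covariant derivatives are given by the same expressions for both fibers.

The data (\ref{eq:conedata}) become polynomials on $\IR^5$, and they satisfy (\ref{eq:twoequations}).
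For $w_C$, this holds because it is the derivative at $\Lambda = 0$ of the metric of constant curvature $\Lambda/4$ in normal coordinates.
So $G_E$ is smooth across $\Sigma$.
Since these data are homogeneous, the proof of Lemma \ref{Lem:inner} applies with $r$ in place of $\ell$.
Therefore
\begin{equation} \label{eq:RicGE}
 \Ric_{G_E} = (m+4) G_E \qquad \text{along} \quad \Sigma.
\end{equation}

We use coordinates $(x,z) \in \Sigma \times \IR^5$ with $|z| = r$.
Then $b^2 g_C = |dz - z \, d\log b|^2$, so $G_E = g_\Sigma + |dz|^2$ along $\Sigma$.
Near a point $(x_0, 0)$, take normal coordinates on $\Sigma$ and divide all coordinates and lengths by $\varrho(x_0)$.
By (\ref{eq:logb}), the rescaled metric $G_E$ is uniformly positive definite and has uniformly bounded derivatives of every order on a ball of uniform size.
The same is true for $g_{S^n}$.
Hence the normal exponential map $\Phi_0$ of $\Sigma$ with respect to $G_E$ has uniformly bounded derivatives on a smaller ball.
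This map is $O(5)$-equivariant and agrees with the identity to first order along $\Sigma$.
Scaling back, we can write $\Phi_0 (x,z) = (\exp^\Sigma_x v, z + e)$, where
\begin{equation} \label{eq:ve}
 |\nabla^l v| + |\nabla^l e| \leq C_l r^{2-l} \varrho^{-1} \qquad \text{for all} \quad l \geq 0.
\end{equation}

By the Gauss lemma and $O(5)$-invariance, the second order Taylor polynomial of $\Phi_0^* G_E$ in $z$ has the form
\[ g_\Sigma + r^2 T + dr^2 + r^2 (1 + \kappa r^2) g_{S^4}, \]
for a symmetric tensor $T$ and a function $\kappa$ on $\Sigma$.
Along $\Sigma$, its Ricci tensor is
\[ (m-1) g_\Sigma - 5 T - (\tr T + 12 \kappa) |dz|^2. \]
So (\ref{eq:RicGE}) forces $T = - g_\Sigma$ and $\kappa = -\frac13$, which are the values for $g_{S^n}$.
Taylor's theorem in the rescaled coordinates now gives
\begin{equation} \label{eq:thirdorder}
 \Phi_0^* G_E - g_{S^n} = O_2 (r^3/\varrho^3).
\end{equation}

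Let $\chi$ be a fixed cutoff function of $r/\lambda^4$, equal to $1$ for $r \leq 5 \lambda^4$ and to $0$ for $r \geq 6 \lambda^4$, and set $\Phi (x,z) = (\exp_x^\Sigma (\chi v), z + \chi e)$.
The bounds (\ref{eq:ve}) also hold for $\chi v$ and $\chi e$.
Since $\lambda^4/\varrho \leq C \eps^4$, the map $\Phi$ is $C^1$-close to the identity of $S^n$, and hence a diffeomorphism.
At scale $r$, it differs from the identity by $O(r/\varrho)$ in $C^3$.
This gives the first estimate and shows that $\Phi_*$ preserves $O_2$-bounds.
Since $\Phi^{-1} = \Phi_0^{-1}$ on $\{ r \leq 3\lambda^4 \}$, the second estimate follows from (\ref{eq:thirdorder}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:variable}]
Let $\chi$ be a fixed cutoff function of $r/\lambda^4$, equal to $1$ for $r \leq \lambda^4$ and to $0$ for $r \geq 2\lambda^4$.
We define
\[ g = \chi G_B + (1-\chi) \td{g}. \]
On $\{ r \geq 2\lambda^4 \}$, this metric is Einstein.
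On $\{ r \leq \lambda^4 \}$, Lemma \ref{Lem:inner} bounds $|{\Ric_g} - (n-1) g|$ by $C \lambda^4 \varrho^{-3} \leq C \eps$.

In the remaining region we have $s^{-\delta} \leq (b/\lambda^4)^\delta = \lambda^9$.
So (\ref{eq:Bohmdecay}) and (\ref{eq:logb}) give $G_B - G_C = O_2 (\lambda^9)$.
Together with Lemma \ref{Lem:Fermi}, this yields
\[ g - \td{g} = O_2 \big( \lambda^9 + \lambda^{12} \varrho^{-3} \big). \]
Since $r \geq \lambda^4$ and $\td{g}$ is Einstein, (\ref{eq:Taylor}) implies
\[ |{\Ric_g} - (n-1) g| \leq C \lambda^{-8} \big( \lambda^9 + \lambda^{12} \varrho^{-3} \big) \leq C \eps. \]
This proves (a).

Assertion (b) holds by construction.
Assertion (c) follows from Lemmas \ref{Lem:inner} and \ref{Lem:Fermi} and the bound
\begin{equation} \label{eq:GvsJ}
 |G - g_\JJ|_{g_\JJ} \leq C \big( s^{-\delta} + r/\varrho \big) \qquad \text{on} \quad \{ b \leq r \leq 6\lambda^4 \},
\end{equation}
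which is a consequence of (\ref{eq:Bohmdecay}) and $b \, ds = dr - r \, d\log b$.
For (d), note that the only non-local ingredients are $\Phi$ and its inverse.
These move points by at most $C \lambda^4$ and are determined by geodesics of length at most $C\lambda^4$.
\end{proof}

\section{The limit space and proof of Theorem \ref{Thm:singular}} \label{sec:limit}
We now let the scale of the resolution go to zero on $K$.

\begin{proof}[Proof of Theorem \ref{Thm:singular}]
By \cite[Chapter VI, Theorem 2]{Ste70}, there is a smooth function $\varrho_\infty$ on $\Sigma \setminus K$ that is comparable to $\dist (\cdot, K)$ and satisfies $|\nabla^l \varrho_\infty| \leq C_l \varrho_\infty^{1-l}$.
Fix a smooth non-decreasing function $\xi$ with $\xi = 1$ on $[0,1]$ and $\xi (t) = t$ for $t \geq 2$.
Set $\varrho_i = i^{-1} \xi (i \varrho_\infty)$ on $\Sigma \setminus K$ and $\varrho_i = i^{-1}$ on $K$.
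These functions are admissible, with constants that do not depend on $i$, and
\begin{equation} \label{eq:rhoi}
 \varrho_i \leq C \big( \dist (\cdot, K) + i^{-1} \big).
\end{equation}
Fix a small $\eps$, and let $\lambda_i$, $b_i$, $g_i$ be the corresponding objects from Proposition \ref{Prop:variable}.
We choose $\eps$ so small that $|{\Ric_{g_i}} - (n-1) g_i| < \min \{ \eta, 1 \}$ and $g_i = g_\JJ$ on $\{ r \geq \pi/4 \}$.
The second property gives the volume bound.

Fix $q_0 \in S^2$ and define $\iota : \Sigma \to M$ by $\iota (x) = (x, q_0)$, so that $\Pi \circ \iota = \id_\Sigma$.
We have $c s \leq f, h \leq C(1+s)$.
So by Proposition \ref{Prop:variable}(b), (c), the maps $\iota$ and $\Pi$ are Lipschitz with respect to $g_i$, uniformly in $i$.
Following a radial segment and then a path in $\{ x \} \times S^2$, we also see that
\begin{equation} \label{eq:radial}
 d_{g_i} \big( p, \iota (x(p)) \big) \leq C \big( r(p) + b_i (x(p)) \big) \qquad \text{whenever} \quad r(p) < \pi/2.
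\end{equation}
After passing to a subsequence, $(M, g_i)$ converges to a compact space $X$.
We may assume that $\iota$ and $\Pi$ converge to Lipschitz maps $\iota_\infty : \Sigma \to X$ and $\Pi_\infty : X \to \JJ$.
Since $\Pi_\infty \circ \iota_\infty = \id_\Sigma$, the set $K' := \iota_\infty (K)$ is bi-Lipschitz equivalent to $K$.

\begin{Claim1}
The set $X \setminus K'$ can be identified with $M \setminus (K \times S^2)$, and the convergence is smooth there.
\end{Claim1}

\begin{proof}
By Proposition \ref{Prop:variable}(b), (d) and (\ref{eq:rhoi}), the metrics $g_i$ are eventually independent of $i$ on each compact subset of $M \setminus (K \times S^2)$.
As $\Pi$ is uniformly Lipschitz, this manifold is mapped bijectively and locally isometrically onto $\Pi_\infty^{-1} (\JJ \setminus K)$.
Suppose now that $p_i \in M$ and $\Pi (p_i) \to x_0 \in K$.
Then $r(p_i) \to 0$, $x(p_i) \to x_0$ and $b_i (x(p_i)) \to 0$.
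By (\ref{eq:radial}), $p_i \to \iota_\infty (x_0)$.
So $\Pi_\infty^{-1} (K) = K'$.
\end{proof}

\begin{Claim2}
For $x_0 \in K$, every tangent cone of $X$ at $\iota_\infty (x_0)$ is $\IR^m \times C(Y)$.
\end{Claim2}

\begin{proof}
This is the tangent cone of $\JJ$ at $x_0$.
So it suffices to show that
\begin{equation} \label{eq:distortion}
 \big| d_{g_i} (p,p') - d_\JJ (\Pi (p), \Pi (p')) \big| = o(t) \qquad \text{as} \quad t \to 0,
\end{equation}
uniformly for $i \geq 1/t$ and $p, p' \in \Pi^{-1} (B^\JJ (x_0, t))$.
By (\ref{eq:radial}) and the Lipschitz bounds, minimizing curves between such points stay in $\Pi^{-1} (B^\JJ (x_0, Ct))$.
On this set, $\varrho_i \leq Ct$ by (\ref{eq:rhoi}).
So there we have $g_i = g_\JJ$ wherever $r \geq C t^4$.

Fix a small $\beta > 0$.
We move $p$ and $p'$ radially into $\{ r \geq \beta t \}$ and join them within this set.
This gives $d_{g_i} (p,p') \leq d_\JJ (\Pi(p), \Pi(p')) + C \beta t$ for small $t$.

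For the opposite inequality, fix $R \geq 1$.
Let $\Pi_R$ be the composition of $\Pi$ with the map that replaces $r$ by $\max \{ r - R b_i, 0 \}$.
It differs from $\Pi$ by $o(t)$.
On $\{ s \leq R \}$, it is the projection to $\Sigma$, which is $(1 + o(1))$-Lipschitz by Proposition \ref{Prop:variable}(c).
On $\{ s \geq R \}$, it is $(1 + C R^{-\delta} + o(1))$-Lipschitz by Proposition \ref{Prop:variable}(b), (c), the bound (\ref{eq:GvsJ}) and $|\nabla b_i| = o(1)$.
Letting $\beta \to 0$ and $R \to \infty$ proves (\ref{eq:distortion}).
\end{proof}

By Claims 1 and 2, the singular set of $X$ is $K'$, and assertions (a) and (b) hold.

\begin{Claim3}
No point of $K'$ has a neighborhood that is homeomorphic to $\IR^n$.
\end{Claim3}

\begin{proof}
Suppose that $U$ is such a neighborhood of $\iota_\infty (x_0)$.
The set $U \cap K'$ is closed in $U$ and has covering dimension at most $n-5$.
By Alexander duality,
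\[ H_2 (U \setminus K'; \IZ) \cong \check{H}_c^{n-3} (U \cap K'; \IZ) = 0. \]
Let $y \in S^{m+3} \setminus \Sigma$ be close to $x_0$.
By (\ref{eq:radial}), the sphere $\{ y \} \times S^2$ lies in $U \setminus K'$.
By Claim 1, the projection $M \to S^2$ is defined and continuous on $X \setminus K'$, and it has degree one on this sphere.
So the sphere is not null-homologous in $U \setminus K'$, which is a contradiction.
\end{proof}

This proves assertion (c).
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:wild}]
For $\eta \leq 1$, the metrics of Theorem \ref{Thm:singular} lie in a fixed class $\MM(n,v,D)$, by Myers' theorem.
By assertions (a) and (c), the homeomorphism type of $X$ determines that of $K$.
Already the circle has uncountably many pairwise non-homeomorphic compact subsets.
The statements about dimension and measure follow from assertion (a).
Finally, the non-manifold points of a compact simplicial complex form a subcomplex, which has finitely many components.
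So $X$ is not triangulable if $K$ is a Cantor set, whereas real analytic varieties are triangulable \cite{Loj64}.
\end{proof}

\end{document}
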